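\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{corintro}[theointro]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\JL}{JL}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
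\newcommand{\VV}{\mathcal{V}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Fl}{\mathrm{Fl}}

\title{The de Rham complex of the Lubin--Tate tower\\ and the Jacquet--Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Junger showed that the supercuspidal part of the de Rham cohomology of the first Lubin--Tate covering realises the Jacquet--Langlands correspondence. We determine the de Rham complex itself. For every discrete series representation $\pi$ of $\GL_{d+1}(K)$, the $\pi$-part of the complex is a resolution of $d+1$ copies of $\JL(\pi)^\vee$. The images of its $d$ differentials are irreducible representations of the division algebra, and each of them determines $\pi$. We list all closed subrepresentations of all the terms. For an arbitrary irreducible $\pi$ and an arbitrary weight, we prove finite length and find the infinite-dimensional constituents. The proof combines an exponentially twisted comparison with the Drinfeld tower, Ardakov's localisation theorem, and translation to the walls.
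\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, with uniformiser $\varpi$ and residue field $\mathbb F_q$. Fix $d\ge1$, put $G=\GL_{d+1}(K)$, and let $D$ be the central division algebra over $K$ of invariant $1/(d+1)$. The Lubin--Tate tower $(M_m)_{m\ge0}$ consists of finite \'etale coverings of a countable union of open balls of dimension $d$. It carries commuting actions of $G$ and $D^*$, and its $\ell$-adic cohomology realises the local Langlands and Jacquet--Langlands correspondences \cite{HT,Boy,Dat}. Junger \cite{Jun} proved a de Rham counterpart for the first covering. A primitive character $\theta$ of $\mathbb F_{q^{d+1}}^*$ gives a representation $\rho(\theta)$ of $D^*$ and a cuspidal representation $\mathrm{DL}(\theta)$ of $\GL_{d+1}(\mathbb F_q)$, and his theorem reads
\begin{equation}\label{eq:junger}
\Hom_{D^*}\big(\rho(\theta),H^i_{\dR,c}(M_1/\varpi^\Z)\big)\cong
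\begin{cases}\mathrm{DL}(\theta)^{d+1}&\text{if } i=d,\\0&\text{otherwise.}\end{cases}
\end{equation}
For $d=1$ all levels are treated in \cite{CDN}, following \cite{DLB}. In any dimension, the compactly supported de Rham cohomology agrees with that of the Drinfeld tower \cite{DRC,Su,DN}.

The spaces $M_m$ are Stein, so their de Rham cohomology is computed by the complex of global differential forms. Its terms are infinite-dimensional representations of $D^*$, of which the cohomology sees only a finite-dimensional part. Their duals are locally analytic \cite{Koh,She}. For $d=1$ and $K=\Q_p$, Li, Su and Wu \cite{LSW} showed that they govern the completed cohomology of quaternionic Shimura curves. They obtained the exact sequence of Theorem~\ref{thA} in that case, and left open whether its infinite-dimensional part has only scalar endomorphisms. See \cite{Xia} for related work on irreducibility. Our aim is to lift \eqref{eq:junger} from the cohomology to the complex, in every dimension, at every level, and without assuming supercuspidality.

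We first introduce the representations involved. We work over the completion $C$ of an algebraic closure of $K$. Let $M_m\to X=\mathbb P^d$ be the Gross--Hopkins period map. For a smooth representation $\pi$ of $G$ of finite length and a $\GL_{d+1}$-homogeneous vector bundle $E$ on $X$, put
\[
E[\pi]=\Hom_G\big(\pi,\varinjlim_m\Gamma(M_m,E)\big).
\]
This is a Fr\'echet space with an action of $D^*$ and of $\g=\mathfrak{sl}_{d+1}(C)$. For such spaces, subrepresentations are closed and irreducibility is topological. The period map is \'etale, so $\Omega^\bullet[\pi]$ is the $\pi$-part of the de Rham complex of the tower. By a \emph{discrete series} we mean an irreducible essentially square-integrable representation of $G$. The correspondence $\JL$ is a bijection from these onto all irreducible smooth representations of $D^*$.

\begin{theointro}\label{thA}
Let $\pi$ be a discrete series. For $1\le i\le d$, let $B^i(\pi)\subset\Omega^i[\pi]$ be the image of the differential.
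\begin{enumerate}
\item There is an exact sequence of representations of $D^*$
\[
0\to\Omega^0[\pi]\to\Omega^1[\pi]\to\cdots\to\Omega^d[\pi]\to(\JL(\pi)^\vee)^{d+1}\to0.
\]
\item Each $B^i(\pi)$ is closed, infinite-dimensional and irreducible. It is contained in every nonzero subrepresentation of $\Omega^i[\pi]$.
\item The space of continuous $D^*$-maps $B^i(\pi)\to B^j(\pi')$ has dimension one if $i=j$ and $\pi\cong\pi'$, and is zero otherwise.
\item The connecting map $(\JL(\pi)^\vee)^{d+1}\to H^1(\g,B^d(\pi))$ is an isomorphism.
\end{enumerate}
\end{theointro}

The terms therefore have lengths $1,2,\dots,2,d+2$, and all their subrepresentations are known. In particular, the nonzero subrepresentations of $\Omega^d[\pi]$ are the inverse images $\Omega_L(\pi)$ of $\JL(\pi)^\vee\otimes L$, where $L$ is a subspace of $C^{d+1}$. Below, $G_m$ is the principal congruence subgroup of level $m$, and the subscript ``cusp'' denotes the contribution of the supercuspidal representations of $G$.

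\begin{corintro}\label{corB}
\begin{enumerate}
\item If $\pi$ is supercuspidal and $\varpi$ acts trivially on it, then for every $m$
\[
\Hom_{D^*}\big(\JL(\pi)^\vee,H^i_{\dR,c}(M_m/\varpi^\Z)_{\rm cusp}\big)\cong
\begin{cases}(\pi^{G_m})^{d+1}&\text{if } i=d,\\0&\text{otherwise.}\end{cases}
\]
\item For a discrete series $\pi$, the isomorphism class of $\Omega_L(\pi)$ determines both $\pi$ and $L$.
\end{enumerate}
\end{corintro}

For $m=1$, the first statement is \eqref{eq:junger} on the supercuspidal part. For $d=1$, the line $L$ is the datum through which \cite{LSW} encode a Hodge filtration. The second statement thus gives the injectivity expected at the end of their introduction.

Most of this structure persists for all representations and all weights. Recall that, by Bott's theorem, an irreducible homogeneous bundle has cohomology in at most one degree.

\begin{theointro}\label{thC}
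Let $\pi$ be an infinite-dimensional irreducible smooth representation of $G$, and let $E$ be an irreducible homogeneous bundle on $X$.
\begin{enumerate}
\item If $H^i(X,E)=0$ for all $i>0$, then $E[\pi]$ is infinite-dimensional and irreducible.
\item Suppose $H^i(X,E)\ne0$ with $i>0$. Then $E[\pi]$ has finite length and a unique irreducible subrepresentation. It has two infinite-dimensional constituents if $i<d$, and one if $i=d$. Its other constituents are tensor products of $H^i(X,E)$ with smooth representations. If $\pi$ is a discrete series, there are no others for $i<d$, and for $i=d$ they form a quotient $(\JL(\pi)^\vee\otimes H^d(X,E))^{d+1}$.
\item Let $t$ be the length of the restriction of $\pi$ to $\SL_{d+1}(K)$. Each infinite-dimensional constituent of $E[\pi]$ is a direct sum of $t$ irreducible $\g$-modules.
\end{enumerate}
\end{theointro}

Here is the plan of the proof. Following the construction of Scholze \cite{Sch}, we view $\pi$ as a sheaf $\FF_\pi$ on $X$. Locally it is an infinite product of vector bundles with connection. We show that it is a coadmissible equivariant $\DD$-module, so that Ardakov's localisation theorem \cite{Ard} applies. Localisation was used for the first Drinfeld covering in dimension one in \cite{PSS,AW2}. Here coadmissibility comes from comparing the two towers in de Rham cohomology twisted by an exponential. The untwisted comparison is due to \cite{DRC,Su,DN}. We prove the form we need by approximating one tower by the other, in the spirit of \cite{Vez,Pan}.

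Localisation controls the functions. Forms of positive degree lie outside the dominant range in which it is an equivalence, and this is where finite-dimensional constituents appear. We bound these constituents by the de Rham cohomology of $\FF_\pi$. For a discrete series we compute that cohomology by $p$-adic uniformisation, adapting the method of \cite{Har,DLB,CDN}. We then isolate the infinite-dimensional constituents by translating to the $d$ singular weights $\OO(-1),\dots,\OO(-d)$. This last step follows the classical wall-crossing arguments of \cite{Vog,Jan}.

\begin{rem}
We do not determine the finite-dimensional constituents when $\pi$ is not a discrete series. Formula \eqref{eq:junger} also says that $\rho(\theta)$ does not occur outside the supercuspidal part in level one, and we do not extend that complement to higher levels. Section~\ref{sec:unif} uses global methods and the known $\ell$-adic cohomology.
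\end{rem}

\subsection*{Conventions}

We put $n=d+1$, $G_0=\GL_n(\OO_K)$, $G_m=1+\varpi^m\mathrm M_n(\OO_K)$ and $D_j=1+\varpi^j\OO_D$ for $m,j\ge1$. The kernel of the reduced norm is $D^1$, so that $\g=\mathrm{Lie}(D^1)\otimes_KC$. Analytic spaces are adic spaces over $C$. Representations of $G$ are smooth and have coefficients in $C$. We fix field isomorphisms $C\cong\mathbb C\cong\overline\Q_\ell$ for some $\ell\neq p$.

Two standard facts are used freely. First, a continuous map of Fr\'echet spaces whose image has finite codimension has closed image. Second, let a compact $p$-adic Lie group act continuously on an affinoid. An element $h$ near $1$ is then near the identity in operator norm, $\log h$ is a derivation which tends to $0$ as $h\to1$, and $h=\exp(\log h)$ \cite[\S3]{Ard}.

\section{The tower of coverings}

We use the following known properties of the tower.

\begin{theo}\label{th:tower}
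\begin{enumerate}
\item \cite{GH,Sch} The spaces $M_m$ are smooth and Stein, and $M_m\to M_0$ is finite \'etale with group $G_0/G_m$. The period map $M_0\to X$ is \'etale and has local sections everywhere. It is equivariant for $D^*$, which acts on $X$ through a splitting $D^*\subset\GL_n(C)$.
\item \cite{FGL}, \cite[Theorems 6.5.4 and 7.2.3]{SW} There is a perfectoid space $M_\infty$ with a continuous action of $G\times D^*$. It is a $G$-torsor over $X$, and $M_\infty/G_m=M_m$. The quotients $M_\infty/D_j$ form the Drinfeld tower, and are \'etale over Drinfeld's open subset of $\A^d$. One has $M_\infty\sim\varprojlim M_m$ and $M_\infty\sim\varprojlim M_\infty/D_j$.
\item \cite{Str} The set of components $\varprojlim\pi_0(M_m)$ is a $K^*$-torsor, on which $G$ and $D^*$ act through $\det^{-1}$ and the reduced norm.
\item \cite{GK1,GK2}, \cite[Theorem 1.1]{DN} The spaces $H^i_\dR(M_m/\varpi^\Z)$ are finite-dimensional smooth representations of $D^*$, dual to $H^{2d-i}_{\dR,c}(M_m/\varpi^\Z)$.
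\end{enumerate}
\end{theo}

The actions are normalised so that $(z,z)$ acts trivially for $z\in K^*$. For a representation $\pi$ of $G$, define a $D^*$-equivariant sheaf with integrable connection on $X$ by
\[
\FF_\pi(U)=\Hom_G\big(\pi,\varinjlim_m\OO(M_m\times_XU)\big).
\]
Then $E[\pi]=\Gamma(X,\FF_\pi\otimes E)$. An unramified twist of $\pi$ multiplies sections by a locally constant function. It twists $\FF_\pi$ and $\JL(\pi)^\vee$ by the same character of $D^*$.

Call an affinoid $U\subset X$ \emph{small} if it lies in a standard chart $\A^d$ and has a section to $M_0$. Fix such a section, and let $U_m\subset M_m$ be the inverse image of its image. An open subgroup of $\OO_D^*$ stabilises all the $U_m$. Write $\pi=\bigoplus_m\pi_{(m)}$, where $\pi_{(0)}=\pi^{G_0}$ and $\pi_{(m)}$ is the $G_0$-stable complement of $\pi^{G_{m-1}}$ in $\pi^{G_m}$. Frobenius reciprocity gives
\begin{equation}\label{eq:prod}
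\FF_\pi(U)=\Hom_{G_0}\big(\pi,\varinjlim\OO(U_m)\big)=\prod_{m\ge0}V_m(U),\qquad V_m(U)=\Hom_{G_0}(\pi_{(m)},\OO(U_m)).
\end{equation}
If $\pi$ is admissible, each $V_m$ is a vector bundle with connection. In general it is a product of such bundles. Hence $\FF_\pi(U)$ is exact in $\pi$, and the cohomology of $\FF_\pi\otimes E$ is computed by any finite covering of $X$ by small affinoids.

For admissible $\pi$, formula \eqref{eq:prod} defines the Fr\'echet topology on $E[\pi]$. On each factor, the action of $D^1$ differentiates to the action of $\g$ by vector fields. So a closed $D^*$-stable subspace of $E[\pi]$ is $\g$-stable.

\begin{lem}\label{lem:findim}
If $\pi$ is irreducible, then $H^*_\dR(X,\FF_\pi)$ is finite-dimensional, and an open subgroup of $D^*$ acts unipotently on it.
\end{lem}

\begin{proof}
After a twist, $\varpi$ acts trivially on $\pi$. Finitely generated representations of $G$ are noetherian, by Bernstein's theorem. So $\pi$ has a left resolution by finite sums of representations $I_m=\text{c-Ind}_{G_m\varpi^\Z}^G1$. The inverse image of a small affinoid in $M_m/\varpi^\Z$ is a disjoint union of affinoids, so $H^*_\dR(X,\FF_{I_m})=H^*_\dR(M_m/\varpi^\Z)$. Apply Theorem~\ref{th:tower}(4) to the first quadrant spectral sequence of the resolution.
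\end{proof}

\section{Twisted de Rham cohomology of the two towers}

Fix an integer $s\ge0$ and $R\in|C^*|$. Put $r=|p|^2/R$, and let $\mathscr T$ be the affinoid algebra of the polydisc $|\xi_1|,\dots,|\xi_s|\le R$. For a smooth affinoid $Z$ and $u\in\OO(Z)^s$, consider the complex
\[
\mathrm{DR}(Z,u)=\Big(\Omega^\bullet(Z)\widehat\otimes\mathscr T,\ \nabla_u=\dd-\sum_a\xi_a\,\dd u_a\wedge\Big).
\]
One may think of its elements as forms multiplied by $e^{-\xi\cdot u}$. If $Z$ is only quasi-compact and separated, we use the \v Cech complex of a finite affinoid covering. By Tate's theorem, the cohomology $H^*(Z,u)$ does not depend on the covering. For $s=0$ it is de Rham cohomology, with no overconvergence condition.

If $|u-u'|\le r$, multiplication by $\exp(\xi\cdot(u'-u))$ is an isomorphism $\mathrm{DR}(Z,u)\to\mathrm{DR}(Z,u')$. These isomorphisms are transitive. So a group which acts on $Z$ and moves $u$ by at most $r$ acts on $H^*(Z,u)$.

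\begin{lem}\label{lem:cartan}
If a compact $p$-adic Lie group acts continuously on $Z$, then an open subgroup acts trivially on $H^*(Z,u)$.
\end{lem}

\begin{proof}
An open subgroup stabilises each member of the covering and moves $u$ by at most $r$. Let $h$ be close to $1$ and put $\eta=\log h$. The action of $h^t$ on the \v Cech complex is analytic in $t\in\Z_p$. By Cartan's formula its derivative is $L_\eta=\nabla_u\iota_\eta+\iota_\eta\nabla_u$. Thus $h$ acts as $\exp(L_\eta)$. Since $L_\eta$ is null-homotopic, so is $h-1$.
\end{proof}

A quasi-compact open $\VV\subset M_\infty$ is stable under $G_m$ and $D_j$ for $m,j$ large. Put $Z_m=\VV/G_m$ and $Y_j=\VV/D_j$. Call $\VV$ \emph{good} if it is affinoid perfectoid and satisfies two conditions:
\begin{itemize}
\item the $Z_m$ are affinoid for large $m$, and $\bigcup\OO(Z_m)$ is dense in $\OO(\VV)$;
\item the $Y_j$ are affinoid for large $j$, and $\bigcup\OO(Y_j)$ is dense in $\OO(\VV)$.
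\end{itemize}
Each condition holds on a basis of opens, by Theorem~\ref{th:tower}(2). Each passes to rational subsets, by approximating the defining functions. If $\VV_2\subset\VV_1$ are affinoid, a rational subset of $\VV_1$ contained in $\VV_2$ is rational in $\VV_2$. So good opens form a basis which is stable under passage to rational subsets.

\begin{prop}\label{prop:flip}
Let $\VV$ be good. Let $u\in\OO(Z_{m_0})^s$ and $u'\in\OO(Y_{j_0})^s$ satisfy $|u-u'|\le r$ on $\VV$. Let $N$ run through the affinoid opens of the products $Z_m\times Y_j$ which contain the image of $\VV$ and on which $|u-u'|\le r$. Then
\[
\varinjlim_m\mathrm{DR}(Z_m,u)\longrightarrow\varinjlim_N\mathrm{DR}(N,u)\cong\varinjlim_N\mathrm{DR}(N,u')\longleftarrow\varinjlim_j\mathrm{DR}(Y_j,u')
\]
are $G_{m_0}\times D_{j_0}$-equivariant quasi-isomorphisms.
\end{prop}

\begin{proof}
The maps are equivariant by construction. The situation is symmetric, so we treat the left one. Fix $j$ and an \'etale map $y:Y_j\to\A^d$. Let $\B(\varepsilon)$ be the closed $d$-dimensional polydisc of radius $\varepsilon\in|C^*|$. For small $\varepsilon$, the implicit function theorem gives a unique map
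\[
e:Y_j\times\B(\varepsilon)\to Y_j,\qquad e(a,0)=a,\quad y(e(a,t))=y(a)+t.
\]
It satisfies $e(e(a,t),t')=e(a,t+t')$, and $(a,t)\mapsto(a,e(a,t))$ is an open immersion onto a neighbourhood of the diagonal. Call two maps to $Y_j$ \emph{$\varepsilon$-close} if together they factor through this neighbourhood.

For large $m$ there is a map $b:Z_m\to Y_j$ whose composite with $\VV\to Z_m$ is $\varepsilon$-close to the projection $\VV\to Y_j$. To see this, rescale $y$ and choose a standard \'etale presentation
\[
\OO(Y_j)=C\langle y,w_1,\dots,w_k\rangle/(f_1,\dots,f_k),\qquad \det(\partial f/\partial w)\text{ invertible}.
\]
Approximate the images of $y,w$ in $\OO(\VV)$ by elements of some $\OO(Z_m)$. On these approximations the $f_a$ are arbitrarily small. The Jacobian is invertible with bounded inverse, as can be checked on $\VV$, which surjects onto $Z_m$. Newton's method then corrects $w$ in $\OO(Z_m)$ and gives $b$.

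The open set $N(b,\varepsilon)=\{(z,e(b(z),t))\}$ is isomorphic to $Z_m\times\B(\varepsilon)$ and contains the image of $\VV$. Its pullback to $\VV\times Y_j$ is the $\varepsilon$-tube around the graph of the projection, which does not depend on $b$. By quasi-compactness, every neighbourhood of this graph contains such a tube. So the sets $N(b,\varepsilon)$, for varying $j$, are cofinal among the $N$.

The map $H^*(Z_m,u)\to H^*(N(b,\varepsilon),u)$ is injective, because of the zero section. Now choose $\varepsilon'<\varepsilon$ and an $\varepsilon'$-close approximation $b':Z_{m'}\to Y_j$, with $m'\ge m$. The transition map factors as
\[
N(b',\varepsilon')=Z_{m'}\times\B(\varepsilon')\subset Z_{m'}\times\B(\varepsilon)=N(b',\varepsilon)\to N(b,\varepsilon).
\]
The functions $u$ do not involve $t$, and termwise integration in $t$ converges after the radius is decreased. So every class on $N(b,\varepsilon)$ restricts on $N(b',\varepsilon')$ to a class coming from $Z_{m'}$. This proves the proposition.
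\end{proof}

Let $\Omega^\bullet_{\rm LT}$ and $\Omega^\bullet_{\rm Dr}$ be the complexes of sheaves on $|M_\infty|$ whose sections on a quasi-compact open $\VV$ are $\varinjlim\Omega^\bullet(Z_m)$ and $\varinjlim\Omega^\bullet(Y_j)$.

\begin{cor}\label{cor:sheaf}
The complexes $\Omega^\bullet_{\rm LT}$ and $\Omega^\bullet_{\rm Dr}$ are connected by $G\times D^*$-equivariant quasi-isomorphisms.
\end{cor}

\begin{proof}
Take $s=0$. The middle term in Proposition~\ref{prop:flip} is functorial in the good open $\VV$. It is unchanged if all small compact open subgroups are used as levels, so it is an equivariant presheaf. Now sheafify.
\end{proof}

\begin{cor}\label{cor:vanish}
Let $\pi$ be admissible, let $U$ be small, and let $u\in\OO(U)^s$. Put
\[
H^*(U,V_m,u)=\Hom_{G_0}(\pi_{(m)},H^*(U_m,u)).
\]
For every sufficiently small open subgroup $H\subset D^*$, one has $H^*(U,V_m,u)^H=0$ for all but finitely many $m$.
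\end{cor}

\begin{proof}
For a quasi-compact open $\VV$ in $\varprojlim U_m$, put $H^*(\VV,u)=\varinjlim H^*(Z_m,u)$. By Lemma~\ref{lem:cartan}, this is a smooth representation of an open subgroup of $G\times D^*$. We claim that, for every small $H$, some $G_k$ acts trivially on $H^*(\VV,u)^H$.

Suppose $\VV$ is good. By density there is $u'$ as in Proposition~\ref{prop:flip}. We may shrink $H$ to $D_j$ with $j\ge j_0$. The proposition and finite Galois descent give $H^*(\VV,u)^{D_j}=H^*(Y_j,u')$. Lemma~\ref{lem:cartan}, applied to the action of $G_{m_0}$ on $Y_j$, proves the claim.

Smooth representations of compact groups are semisimple. So, by Mayer--Vietoris, the claim passes from $\VV_1$, $\VV_2$ and $\VV_1\cap\VV_2$ to $\VV_1\cup\VV_2$. By induction it holds for finite unions of rational subsets of a good open, that is, for all its quasi-compact opens. A second induction gives it in general.

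Take $\VV=\varprojlim U_m$. The space $H^*(U_m,u)$ injects into $H^*(\VV,u)$, and $\pi_{(m)}$ has no $G_k$-coinvariants for $m>k$.
\end{proof}

\section{Equivariant differential operators on the period space}

Let $\Fl$ be the variety of full flags and $f:\Fl\to X$ the projection. We recall what we need from \cite{Ard}, where the base field may be $C$.

Let $U'\subset\Fl$ be an affinoid with coordinates, stable under a small open subgroup $H\subset D^1$. Ardakov completes the ring $\mathcal R=\DD(U')\rtimes H$ to a Fr\'echet--Stein algebra $\varprojlim A_k$. Here $A_k$ is a noetherian Banach algebra. It is obtained by completing $\DD(U')$ along the $p^k$-th multiple of a Lie lattice, and imposing $h=\exp(\log h)$ for $h$ in an open subgroup $H_k$. The groups $H_k$ shrink to $1$.

A \emph{coadmissible} module is a limit of finitely generated $A_k$-modules $Q_k$ with $A_k\otimes_{A_{k+1}}Q_{k+1}=Q_k$. Its coadmissible submodules are exactly its closed submodules \cite[\S3]{ST}. An equivariant $\DD$-module on $\Fl$ is coadmissible if, locally, its sections are coadmissible and restriction to smaller affinoids is given by completed tensor product.

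\begin{theo}[Ardakov]\label{th:ard}
Let $H$ be an open subgroup of $D^1$.
\begin{enumerate}
\item Global sections give an equivalence from the abelian category of coadmissible $H$-equivariant $\DD$-modules on $\Fl$ to that of coadmissible modules with trivial infinitesimal character over the distribution algebra $D(H,C)$. This algebra is a completion of $U(\g)\rtimes H$. The inverse functor is localisation; in particular, global sections topologically generate each such sheaf.
\item These sheaves have no higher cohomology on $\Fl$.
\end{enumerate}
\end{theo}

\begin{proof}
Part (1) is \cite[Theorem C and \S6]{Ard}. Part (2) follows from the ingredients of its proof. Cover $\Fl$ by the generic fibres of the translates of the big cell in the smooth formal model, and shrink $H$ so that it stabilises them. By the equivariant theorems of Tate and Kiehl \cite[\S4.4]{Ard}, the \v Cech complex of this covering computes the cohomology. It is an inverse limit, with dense transition maps, of \v Cech complexes of coherent modules over the completed sheaves of differential operators on the formal model. These modules have no higher cohomology (\cite[\S5]{Ard}, extending \cite[\S6]{AW1}). Their global sections are the Banach modules which define the coadmissible module in (1). The topological Mittag-Leffler theorem gives (2).
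\end{proof}

Define $\FF'_\pi$ on $\Fl$ by $\FF'_\pi(U')=\Hom_G(\pi,\varinjlim\OO(M_m\times_XU'))$. Over a small affinoid of $X$ it equals $\prod f^*V_m$. The fibres of $f$ are flag varieties, so $H^j(\Fl,\FF'_\pi)=H^j(X,\FF_\pi)$.

\begin{prop}\label{prop:coad}
If $\pi$ has finite length, then $\FF'_\pi$ is a coadmissible $D^1$-equivariant $\DD$-module. Hence $\Omega^0[\pi]$ is coadmissible, and $H^j(X,\FF_\pi)=0$ for $j>0$.
\end{prop}

\begin{proof}
Let $U$ be small, with coordinates $x=(x_1,\dots,x_d)$. The map $f$ is trivial over $U$. Let $U'$ be an affinoid in the product of $U$ with a big cell of the fibre, and let $\partial_a=\partial/\partial x_a$. Take $H$ small enough to stabilise $U'$ and the $U_m$. Put
\[
Q_{k,m}=A_k\otimes_{\mathcal R}f^*V_m(U').
\]
This is a finitely generated $A_k$-module, hence a Banach module.

\emph{For fixed $k$, we have $Q_{k,m}=0$ for almost all $m$.} Let $\varphi:V_m(U)\to Q_{k,m}$ be the natural map. It is $\OO(U)$-linear, hence continuous. Let $Q$ be the closure of its image. It is stable under $\OO(U)$, the $\partial_a$ and $H$. An element $h\in H_k$ near $1$ acts on $Q$ as the exponential of the vector field $\log h$ on $U$, because vertical vector fields kill $Q$.

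Choose $R$ at least as large as the norms of the $\partial_a$ in $A_k$, and take $s=d$, $u=x$. Form the twisted de Rham complex of $U$ with coefficients in $Q$. Its top term is $Q\widehat\otimes\mathscr T$, and the exact forms are the sum of the images of the operators $\partial_a-\xi_a$. They are therefore killed by the continuous map
\[
\lambda:Q\widehat\otimes\mathscr T\to Q,\qquad v\otimes\xi^\alpha\mapsto\partial^\alpha v.
\]
By the Leibniz rule, every $h$ in a small open subgroup $H'\subset H_k$ acts on this complex as $\exp(L_{\log h})$, as in Lemma~\ref{lem:cartan}. We can choose $H'$ independently of $m$, because the norms of all the operators involved are bounded in terms of $A_k$ and $R$. On top forms $L_{\log h}$ has exact image, so $\lambda$ is $H'$-invariant. Hence $\lambda\circ\varphi$ induces an $H'$-invariant map
\[
H^d(U,V_m,x)\to Q,
\]
which sends the class of $v\,\dd x_1\wedge\dots\wedge\dd x_d$ to $\varphi(v)$.

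A small open subgroup $Z\subset K^*$ acts trivially on $\pi$. As a subgroup of $D^*$ it then acts trivially on every $V_m$, and $H'Z$ is open in $D^*$. By Corollary~\ref{cor:vanish}, $H^d(U,V_m,x)$ has no $H'$-invariants for large $m$. The action factors through a finite quotient by Lemma~\ref{lem:cartan}, so there are no coinvariants either. Thus $\varphi=0$ and $Q_{k,m}=0$.

\emph{For fixed $m$, we have $Q_{k,m}=f^*V_m(U')$ for large $k$.} Indeed, for large $k$ the action of $\mathcal R$ on the Banach space $f^*V_m(U')$ extends to $A_k$. The continuous map $f^*V_m(U')\to Q_{k,m}$ then has dense image and a continuous left inverse, so it is bijective.

Consequently $Q_k=\bigoplus_mQ_{k,m}$ is finitely generated, $A_k\otimes_{A_{k+1}}Q_{k+1}=Q_k$, and
\[
\varprojlim_kQ_k=\prod_mf^*V_m(U')=\FF'_\pi(U')
\]
as Fr\'echet spaces. If $U''\subset U'$, then $\DD(U'')\otimes_{\DD(U')}f^*V_m(U')=f^*V_m(U'')$. So the formation of $Q_k$ commutes with restriction, and $\FF'_\pi$ is coadmissible. The other assertions follow from Theorem~\ref{th:ard}. The coadmissible topology on $\Omega^0[\pi]$ is the given one, by the open mapping theorem.
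\end{proof}

\section{Invariant subspaces of functions}

\begin{prop}\label{prop:synth}
Let $\pi$ have finite length, and let $W\subset\Omega^0[\pi]$ be a closed $\g$-stable subspace. For $z\in M_\infty(C)$, put
\[
\pi_z=\{v\in\pi:\ \varphi(v)(z)=0\text{ for all }\varphi\in W\}.
\]
Then $\pi_{gz}=g\pi_z$, and $\pi_z$ depends only on the image of $z$ in $\varprojlim\pi_0(M_m)$. Moreover $W$ consists of all $\varphi$ such that $\varphi(v)(z)=0$ for all $z$ and all $v\in\pi_z$.
\end{prop}

\begin{proof}
The first formula is clear. By restriction to $\pi^{G_m}$, the elements of $W$ give sections of the trivial bundle $\OO\otimes(\pi^{G_m})^*$ on $M_m$. They generate a coherent subsheaf $\mathcal W_m$ which is stable under $\g$. The vector fields in $\g$ generate the tangent sheaf, so $\mathcal W_m$ is a subconnection of a trivial connection. On each component it is therefore constant. Its fibre at $z$ is the annihilator of $\pi_z\cap\pi^{G_m}$. This proves the second assertion.

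Let $\varphi$ satisfy the stated vanishing conditions. Then its restriction to $\pi^{G_m}$ is a section of $\mathcal W_m$ for every $m$. Let $U$ be small. Since $U_m\to U$ is faithfully flat, the image of $\varphi$ in $\prod_{m'\le m}V_{m'}(U)$ lies in the $\OO(U)$-span of the image of $W$. Hence $\varphi$ lies in the closure of $\OO(U)W$ in $\FF_\pi(U)$.

Let $H\subset D^1$ be any open subgroup, and let $W_H$ be the closed span of $HW$. It is a closed $D(H,C)$-submodule. By Theorem~\ref{th:ard}, it is the space of global sections of a coadmissible subsheaf of $\FF'_\pi$. The local sections of this subsheaf are closed $\OO$-submodules containing $W$, so they contain $\varphi$. Thus $\varphi\in W_H$ for every $H$.

Finally fix $m$ and a finite covering of $X$ by small affinoids. A sufficiently small $H$ acts on the Banach space $\prod_U\prod_{m'\le m}V_{m'}(U)$ by exponentials of elements of $\g$. The images of $W$ and $W_H$ in this space then have the same closure. These Banach spaces define the topology of $\Omega^0[\pi]$, and $W$ is closed. So $\varphi\in W$.
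\end{proof}

\begin{cor}\label{cor:fun}
\begin{enumerate}
\item If $\pi$ has finite length, then $\pi'\mapsto\Omega^0[\pi/\pi']$ is a bijection from the $G$-subrepresentations of $\pi$ to the $D^*$-subrepresentations of $\Omega^0[\pi]$.
\item Let $\pi$ be irreducible, with restriction of length $t$ to $\SL_n(K)$. Then $\FF_\pi=\FF_1\oplus\dots\oplus\FF_t$ as a sheaf with connection, and each $\Gamma(X,\FF_k)$ is an irreducible $\g$-module.
\end{enumerate}
\end{cor}

\begin{proof}
(1) If $W$ is $D^*$-stable, then $\pi_z$ is independent of $z$, because $D^*$ is transitive on components. So it is a $G$-stable subspace $\pi'$, and $W=\Omega^0[\pi/\pi']$. Conversely $\Omega^0[\pi/\pi']$ determines $\pi'$, because it topologically generates $\FF'_{\pi/\pi'}$.

(2) The subgroup $G^+=K^*\SL_n(K)$ is open, normal and of finite index. So $\pi=\sigma_1\oplus\dots\oplus\sigma_t$, with each $\sigma_k$ irreducible under $\SL_n(K)$. Let $e_k$ be the projectors. By Theorem~\ref{th:tower}(3), $M_\infty=\coprod_{g\in G/G^+}gM^+$ for an open and closed $G^+$-stable subspace $M^+$. Define a horizontal projector of $\FF_\pi$ by sending $\varphi$ to the section whose value at $v$ is $\varphi(ge_kg^{-1}v)$ on $gM^+$. Let $\FF_k$ be its image. It is nonzero, so it has nonzero global sections by Theorem~\ref{th:ard}.

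Let $W\subset\Gamma(X,\FF_k)$ be closed, $\g$-stable and nonzero, and fix $z\in M^+(C)$. The subspace $\pi_z$ is stable under $\SL_n(K)$. It determines $W$, because $G$ is transitive on components. It is proper and contains $\bigoplus_{l\ne k}\sigma_l$, so it equals this sum. Hence $W=\Gamma(X,\FF_k)$.
\end{proof}

\section{Relation with uniformised projective varieties}\label{sec:unif}

In this section we compute $H^*_\dR(X,\FF_\pi)$ for a discrete series $\pi$. Let $T$ be a $G$-space which is a finite union of quotients $\Gamma\backslash G$, with $\Gamma$ discrete, cocompact and torsion-free. Put $S_T=T\times^GM_\infty$. Each $S_T/D_j$ is finite \'etale over a finite union of compact quotients of Drinfeld space. It is therefore a smooth projective variety \cite{Mus}. Write $H^b_c=\varinjlim_jH^b_c(M_\infty/D_j,\overline\Q_\ell)$. We use the following known results.

\begin{theo}\label{th:ladic}
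Let $\sigma$ be a discrete series.
\begin{enumerate}
\item \cite{Har,Far} There is a $D^*$-equivariant spectral sequence, functorial in $T$,
\[
\Tor^G_a(H^b_c,\mathcal C^\infty(T))\Longrightarrow\varinjlim_jH^{b-a}(S_T/D_j,\overline\Q_\ell).
\]
\item \cite{HT,Boy,FGL,Dat} One has $\Tor^G_a(H^b_c,\sigma)=0$ unless $b=d+a$, and the sum of the remaining groups is $\JL(\sigma)^n$.
\item \cite{Clo,Lab} There are a totally real field $F$, a place $v$ with $F_v=K$, and a unitary group $\mathbf U/F$ which is compact at infinity and satisfies $\mathbf U(F_v)=G$, with the following property. Let $\mathcal A$ be the space of locally constant functions on $\mathbf U(F)\backslash\mathbf U(\A_F^\infty)$. For some irreducible representation $\Pi^v$ of $\mathbf U(\A_F^{\infty,v})$, the multiplicity space of $\Pi^v$ in $\mathcal A$ is a nonzero finite sum of copies of one unramified twist of $\sigma$.
\end{enumerate}
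\end{theo}

Part (2) is Boyer's description of $H^b_c$ combined with Dat's computation of extensions between elliptic representations; see \cite[Th\'eor\`eme 4.1.2 and \S2.1]{Dat}. For (3), take $[F:\Q]$ even and $\mathbf U$ quasi-split at all finite places. Limit multiplicities give an automorphic representation $\Pi$ whose component at $v$ is an unramified twist of $\sigma$. Base change \cite[Corollaire 5.3]{Lab} is compatible with the local component at the split place $v$. So $\Pi^v$ determines $\Pi_v$, by strong multiplicity one for $\GL_n$.

For any representation $\sigma$ of $G$, define a sheaf with connection on $X$ by
\[
\GG_\sigma(U)=\Gamma(M_\infty\times_XU,\ \sigma\otimes\Omega^0_{\rm LT})^G.
\]
For small $U$ this is $(\sigma\otimes\varinjlim\OO(U_m))^{G_0}$. The construction commutes with direct sums. For admissible $\pi$, the sheaf $\GG_{\pi^\vee}$ is the subsheaf of $\FF_\pi$ given by $\bigoplus V_m\subset\prod V_m$.

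\begin{prop}\label{prop:ds}
If $\pi$ is a discrete series, then $H^i_\dR(X,\FF_\pi)$ is zero for $i\ne d$, and is $(\JL(\pi)^\vee)^n$ for $i=d$.
\end{prop}

\begin{proof}
We first treat $\GG_{\pi^\vee}$. The maps $M_\infty\to\Gamma\backslash M_\infty$ are local isomorphisms, so Corollary~\ref{cor:sheaf} descends to $S_T$. The inverse image in $S_T$ of a small affinoid $U$ is $T\times^{G_0}\varprojlim U_m$, a finite union of copies of $\varprojlim U_m$. On it, $\Omega^i_{\rm LT}$ has no higher cohomology, and its sections are $(\GG_{\mathcal C^\infty(T)}\otimes\Omega^i)(U)$. Therefore
\[
H^i_\dR(X,\GG_{\mathcal C^\infty(T)})=H^i(S_T,\Omega^\bullet_{\rm LT})=H^i(S_T,\Omega^\bullet_{\rm Dr})=\varinjlim_jH^i_\dR(S_T/D_j).
\]
For projective varieties, GAGA and the comparisons with singular cohomology identify de Rham and $\ell$-adic cohomology, through $C\cong\mathbb C\cong\overline\Q_\ell$. All these identifications are functorial in $T$ and $D^*$-equivariant.

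Apply this to $T=\mathbf U(F)\backslash\mathbf U(\A_F^\infty)/K^v$, with $\mathbf U$ as in Theorem~\ref{th:ladic}(3) for $\sigma=\pi^\vee$. Pass to the limit over small levels $K^v$. The representation $\mathcal A$ is semisimple, so we may take $\Pi^v$-isotypic parts. Parts (1) and (2) of Theorem~\ref{th:ladic} show, after untwisting, that $H^i_\dR(X,\GG_{\pi^\vee})$ vanishes for $i\ne d$ and has semisimplification $(\JL(\pi)^\vee)^n$ for $i=d$. It is smooth and has a central character, so it is semisimple.

It remains to show that $\GG_{\pi^\vee}\subset\FF_\pi$ induces an isomorphism in de Rham cohomology. Fix a finite covering by small affinoids, and let $\mathcal Q$ be the quotient of the two \v Cech--de Rham complexes. Let $H\subset\OO_D^*$ be a small open subgroup. By what precedes and Lemma~\ref{lem:findim}, we may assume that $H$ acts unipotently on $H^*(\mathcal Q)$. Choose topological generators $h_1,\dots,h_k$ of $H$ and put
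\[
\Delta=\sum_a(1-h_a^{-1})(1-h_a).
\]
Then $\Delta$ is nilpotent on $H^*(\mathcal Q)$.

On the other hand, $\Delta$ is invertible on any representation of a finite quotient of $H$ which has no invariants. This is seen over $\mathbb C$, where $\Delta$ is positive definite. For each intersection $U$ of members of the covering, Corollary~\ref{cor:vanish} with $s=0$ now shows that $\Delta$ is bijective on
\[
\prod_mH^*_\dR(U,V_m)\Big/\bigoplus_mH^*_\dR(U,V_m).
\]
By the \v Cech spectral sequence, $\Delta$ is bijective on $H^*(\mathcal Q)$. So $H^*(\mathcal Q)=0$.
\end{proof}

\section{Cohomology of the sheaves of differential forms}

Let $S=H^0(X,\OO(1))$, with basis $z_0,\dots,z_d$. Write $\FF=\FF_\pi$ and $P_k=P_k(\pi)=\Gamma(X,\FF(k))$. A section of $\FF(k)$ is a homogeneous section of degree $k$ of the pullback of $\FF$ to the cone over $X$. So $z_a$ and $\partial_a=\partial/\partial z_a$ act on $\bigoplus_k\FF(k)$, and $\mathfrak{gl}_n$ acts through the operators $z_a\partial_b$. On $\FF(k)$ we have
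\begin{equation}\label{eq:euler}
\sum_az_a\partial_a=k,\qquad\sum_a\partial_az_a=k+n.
\end{equation}
Contraction with the Euler vector field gives exact sequences of homogeneous bundles
\begin{equation}\label{eq:koszul}
0\to\Omega^i\to\Lambda^iS\otimes\OO(-i)\xrightarrow{\ \iota\ }\Omega^{i-1}\to0\qquad(1\le i\le d).
\end{equation}

\begin{prop}\label{prop:hodge}
Let $\pi$ be irreducible.
\begin{enumerate}
\item The spaces $H^j(X,\FF\otimes\Omega^i)$ with $j>0$ are finite-dimensional. So is the cohomology of the complex $\Omega^\bullet[\pi]$.
\item If $\pi$ is a discrete series, then $H^j(X,\FF\otimes\Omega^i)=0$ for $j>0$. Hence $\Omega^\bullet[\pi]$ computes $H^*_\dR(X,\FF)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $k\ne-n$, the second identity in \eqref{eq:euler} makes $\FF(k)$ a direct summand of $\FF(k+1)^n$, as a sheaf of vector spaces. By Proposition~\ref{prop:coad}, the sheaves $\FF,\FF(-1),\dots,\FF(-d)$ therefore have no higher cohomology. Now \eqref{eq:koszul} gives
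\[
H^j(X,\FF\otimes\Omega^{i-1})\cong H^{j+1}(X,\FF\otimes\Omega^i)\qquad(j\ge1,\ 1\le i\le d).
\]
So for $j\ge1$ the space $H^j(X,\FF\otimes\Omega^i)$ depends only on $a=i-j$. Call it $\mathsf H_a$. Taking $i=0$ shows that $\mathsf H_a=0$ for $a<0$.

Consider the spectral sequence $E_1^{i,j}=H^j(X,\FF\otimes\Omega^i)\Rightarrow H^{i+j}_\dR(X,\FF)$. For $0\le a\le d-1$ we have $E_1^{d,d-a}=\mathsf H_a$. No differential leaves this term. Those which arrive come from subquotients of the $\mathsf H_{a'}$ with $a'<a$. What survives is a subspace of $H^{2d-a}_\dR(X,\FF)$.

By induction on $a$ and Lemma~\ref{lem:findim}, every $\mathsf H_a$ is finite-dimensional. For a discrete series, the same induction and Proposition~\ref{prop:ds} give $\mathsf H_a=0$, since $2d-a>d$. The assertions about $\Omega^\bullet[\pi]=E_1^{\bullet,0}$ follow from the spectral sequence.
\end{proof}

\section{Translation to the walls}

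Throughout this section $1\le i\le d$.

\begin{lem}\label{lem:wall}
\begin{enumerate}
\item If $\pi$ has finite length, every subrepresentation of $P_{-i}(\pi)$ has the form $P_{-i}(\pi/\pi')$.
\item If $\pi$ is irreducible and infinite-dimensional, then $P_{-i}(\pi)$ is nonzero and irreducible. For the summands $\FF_k$ of Corollary~\ref{cor:fun}, each $\Gamma(X,\FF_k(-i))$ is a nonzero irreducible $\g$-module.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W\subset P_{-i}$ be closed and $\g$-stable. Let $W'\subset P_0$ be the closed span of the $z^\beta W$ with $|\beta|=i$. It is $\g$-stable, and it is $D^*$-stable if $W$ is. We claim that
\[
W=\{\varphi\in P_{-i}:\ z^\alpha\varphi\in W'\text{ whenever }|\alpha|=i\}.
\]
The degree zero part of the Weyl algebra is generated by the $z_a\partial_b$, so $\partial^\alpha W'\subset W$ for $|\alpha|=i$. By \eqref{eq:euler},
\[
\sum_{a_1,\dots,a_i}\partial_{a_1}\cdots\partial_{a_i}\,z_{a_i}\cdots z_{a_1}\varphi=(n-1)(n-2)\cdots(n-i)\,\varphi.
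\]
The constant is nonzero, which proves the claim. Everything except the nonvanishing now follows from Corollary~\ref{cor:fun}.

Suppose $\Gamma(X,\FF_k(-i))=0$. Then all the $\partial_a$ kill $\Gamma(X,\FF_k(1-i))$. If $i>1$, this space vanishes by the first identity in \eqref{eq:euler}. Continuing, we find that every $\varphi\in\Gamma(X,\FF_k)$ is horizontal. The functions $\varphi(v)$ are then locally constant, hence invariant under $\SL_n(K)$. But $\pi$ has no $\SL_n(K)$-coinvariants, so $\varphi=0$. This contradicts Corollary~\ref{cor:fun}.
\end{proof}

The irreducible homogeneous bundles $E_\lambda$ are indexed by the weights $\lambda=(\lambda_0;\lambda_1\ge\dots\ge\lambda_d)$. The weight of $\OO(k)$ is $(k;0,\dots,0)$, and that of $\Omega^j$ is $\omega_j=(-j;1^j,0^{d-j})$. Put $\delta=(d,d-1,\dots,0)$. The Casimir element of $\mathfrak{gl}_n$ acts on the sheaf $E_\lambda$ by the scalar $|\lambda+\delta|^2$, up to an additive constant which depends only on $\sum\lambda_a$. This is an identity of differential operators, so it also holds on $\FF\otimes E_\lambda$. Let $c_i$ be the scalar for $\OO(-i)$.

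For a subquotient $W$ of some $\Omega^j[\pi]$, let $T_iW$ be the generalised $c_i$-eigenspace of the Casimir element in $(\Lambda^iS)^*\otimes W$. The bundle $(\Lambda^iS)^*\otimes\Omega^j$ has a finite filtration by irreducible homogeneous bundles. So the Casimir element satisfies a polynomial equation, and $T_iW$ is the image of a continuous projector. In particular $T_i$ is exact.

\begin{lem}\label{lem:cas}
\begin{enumerate}
\item The inclusion in \eqref{eq:koszul} induces, by contraction, an isomorphism $T_i\Omega^i[\pi]\to P_{-i}$.
\item $T_i\Omega^j[\pi]=0$ unless $j\in\{i-1,i\}$.
\item The Casimir element does not act by $c_i$ on $(\Lambda^iS)^*$. Hence $T_i$ kills finite-dimensional subquotients.
\end{enumerate}
\end{lem}

\begin{proof}
By Pieri's rule, the graded pieces of $(\Lambda^iS)^*\otimes\Omega^j$ are the $E_{\omega_j-\nu}$, each once. Here $\nu\in\{0,1\}^n$ has $i$ entries equal to $1$, and the last $d$ entries of $\omega_j-\nu+\delta$ must be strictly decreasing.

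The vector $\omega_j+\delta$ is a permutation of $\delta$, with first entry $d-j$. So $|\omega_j+\delta-\nu|^2$ is minimal exactly when $\nu$ marks its $i$ largest entries. The entries of the resulting vector are $0,\dots,d-1$, with $d-i$ repeated. These are the entries for $\OO(-i)$, so the minimum corresponds to $c_i$. This $\nu$ is allowed only if one copy of $d-i$ is the first entry, which means $j=i$ or $j=i-1$. This proves (2).

For $j=i$, the only piece with eigenvalue $c_i$ is the quotient $\OO(-i)$ given by contraction. So the $c_i$-part of the sheaf $\FF\otimes(\Lambda^iS)^*\otimes\Omega^i$ maps isomorphically onto $\FF(-i)$. This proves (1).

The highest weight of $(\Lambda^iS)^*$ is $-\nu$, where $\nu$ marks the $i$ smallest entries of $\delta$. Since $0<i<n$, this does not give the minimum. Finally, the Casimir element kills $\Omega^j[\pi]$, so $\g$ acts trivially on its finite-dimensional subquotients. This proves (3).
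\end{proof}

For any irreducible infinite-dimensional $\pi$, define
\[
B^i(\pi)=\text{image of }\ \dd\circ\iota:\Lambda^iS\otimes P_{-i}\to\Omega^{i-1}[\pi]\to\Omega^i[\pi].
\]
The cokernel of $\iota$ is $H^1(X,\FF\otimes\Omega^i)$. By Proposition~\ref{prop:hodge}, $B^i(\pi)$ has finite codimension in the space of closed forms, so it is a closed subspace. For a discrete series $\iota$ is surjective, and this definition agrees with that of Theorem~\ref{thA}.

\begin{theo}\label{th:struct}
Let $\pi$ and $\pi'$ be irreducible and infinite-dimensional.
\begin{enumerate}
\item $B^i(\pi)$ is infinite-dimensional and irreducible. It lies in every nonzero subrepresentation of $\Omega^i[\pi]$.
\item $\Omega^i[\pi]$ has finite length. Its infinite-dimensional constituents are $B^i(\pi)$ and, if $i<d$, $B^{i+1}(\pi)$. The other constituents are smooth.
\item The space of continuous $D^*$-maps $B^i(\pi)\to B^j(\pi')$ has dimension one if $i=j$ and $\pi\cong\pi'$, and is zero otherwise.
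\item $B^i(\pi)$ is a direct sum of $t$ irreducible $\g$-modules, with $t$ as in Corollary~\ref{cor:fun}.
\end{enumerate}
\end{theo}

\begin{proof}
(1) The quotient $\Omega^i[\pi]/B^i(\pi)$ is an extension of a closed subspace of $\Omega^{i+1}[\pi]$ by a finite-dimensional space. By Lemma~\ref{lem:cas} it is killed by $T_i$. So $T_iB^i(\pi)=P_{-i}$, which is nonzero. In particular $B^i(\pi)$ is infinite-dimensional.

Let $W\subset\Omega^i[\pi]$ be a nonzero subrepresentation. The inclusion $W\subset\Lambda^iS\otimes P_{-i}$ gives a nonzero map $(\Lambda^iS)^*\otimes W\to P_{-i}$, so $T_iW\ne0$. As $P_{-i}$ is irreducible, $T_iW=T_i\Omega^i[\pi]$. Thus $T_i(\Omega^i[\pi]/W)=0$. Now consider the map
\[
\dd\circ\iota:\Lambda^iS\otimes P_{-i}\to\Omega^i[\pi]/W.
\]
Its adjoint sends $P_{-i}$ into $T_i(\Omega^i[\pi]/W)$, so it is zero. Hence $W\supset B^i(\pi)$. This also shows that $B^i(\pi)$ is irreducible.

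(2) Put $B^{d+1}(\pi)=0$, and use the filtration
\[
0\subset B^i(\pi)\subset\ker\dd\subset\dd^{-1}B^{i+1}(\pi)\subset\Omega^i[\pi].
\]
Its second and fourth graded pieces are finite-dimensional. The Lie algebra acts trivially on them, so they are smooth.

(3) The representation $B^j(\pi')$ is a subquotient of both $\Omega^j[\pi']$ and $\Omega^{j-1}[\pi']$. So $T_iB^j(\pi')=0$ for $j\ne i$, by Lemma~\ref{lem:cas}. A nonzero map $\psi:B^i(\pi)\to B^j(\pi')$ is injective, hence so is $T_i\psi$. This forces $j=i$.

The graph of $T_i\psi$ is a subrepresentation of $P_{-i}(\pi\oplus\pi')$. By Lemma~\ref{lem:wall} it comes from a quotient of $\pi\oplus\pi'$. It is the graph of a nonzero map, so we must have $\pi\cong\pi'$, and $T_i\psi$ is a scalar $c$. Then $\psi-c$ is not injective, so it is zero.

(4) The construction of $B^i(\pi)$ respects the decomposition $\FF=\bigoplus\FF_k$. The proof of (1) applies to each $\FF_k$ and to closed $\g$-stable subspaces, by the last assertion of Lemma~\ref{lem:wall}.
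\end{proof}

\section{Realisation of the Jacquet--Langlands correspondence}

\begin{proof}[Proof of Theorem~\ref{thA}]
Part (1) follows from Propositions~\ref{prop:ds} and~\ref{prop:hodge}. Parts (2) and (3) are contained in Theorem~\ref{th:struct}.

For (4), Proposition~\ref{prop:hodge} and \eqref{eq:koszul} give exact sequences
\[
0\to\Omega^i[\pi]\to\Lambda^iS\otimes P_{-i}\to\Omega^{i-1}[\pi]\to0\qquad(1\le i\le d).
\]
The $\g$-cohomology of the middle term is $\Ext^*_\g((\Lambda^iS)^*,P_{-i})$. The centre of $\mathfrak{gl}_n$ acts on these two modules by the same character. So, by Lemma~\ref{lem:cas}(3), the Casimir element of $\g$ acts on them by different scalars, and the Ext groups vanish. Hence
\[
H^k(\g,\Omega^d[\pi])=H^{k-d}(\g,\Omega^0[\pi]).
\]
This is zero for $k\le1$, because $H^0(\g,\Omega^0[\pi])=\ker\dd=0$. The long exact sequence for $B^d(\pi)\subset\Omega^d[\pi]$ gives (4).
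\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
(1) A supercuspidal $\pi$ is projective as a representation of $G/\varpi^\Z$, and the spaces $M_m/\varpi^\Z$ are Stein. So the cohomology of $\Omega^\bullet[\pi]$ is $\Hom_G(\pi,\varinjlim H^*_\dR(M_m/\varpi^\Z))$. By Theorem~\ref{thA}, the supercuspidal part of $\varinjlim H^*_\dR(M_m/\varpi^\Z)$ lies in degree $d$ and equals
\[
\bigoplus_\pi\pi\otimes(\JL(\pi)^\vee)^n.
\]
Poincar\'e duality gives the same formula with compact supports. Take $G_m$-invariants and the multiplicity space of $\JL(\pi)^\vee$.

(2) An isomorphism $\Omega_L(\pi)\cong\Omega_{L'}(\pi')$ identifies the unique irreducible subrepresentations. By Theorem~\ref{thA}(3), we have $\pi\cong\pi'$, and the isomorphism is a scalar on $B^d(\pi)$. So the two connecting maps have the same image in $H^1(\g,B^d(\pi))$. By Theorem~\ref{thA}(4), these images are $\JL(\pi)^\vee\otimes L$ and $\JL(\pi)^\vee\otimes L'$.
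\end{proof}

\begin{proof}[Proof of Theorem~\ref{thC}]
For $E=\Omega^i$ with $1\le i\le d$, the result is Theorem~\ref{th:struct} together with Theorem~\ref{thA}. For $E=\OO(-i)$ with $0\le i\le d$, it is Corollary~\ref{cor:fun} and Lemma~\ref{lem:wall}. The spaces $P_{-i}$ are infinite-dimensional, because $\Lambda^iS\otimes P_{-i}$ surjects onto $B^i(\pi)$ for $i\ge1$, and $\dd P_0\supset B^1(\pi)$. We reduce the general case to these bundles.

Let $\mu,\mu'$ be integral weights such that $\mu+\delta$ and $\mu'+\delta$ are weakly decreasing and have the same stabiliser in the symmetric group. The translation functor $T_\mu^{\mu'}$ tensors with the algebraic representation of extremal weight $\mu'-\mu$, and then projects to the infinitesimal character of $\mu'$. It is an equivalence between the categories of all $\mathfrak{gl}_n$-modules with these generalised infinitesimal characters, and its inverse is the adjoint functor $T_{\mu'}^\mu$ \cite[Theorem 4.1]{BG}. On our modules the projectors and adjunction maps are continuous and $D^*$-equivariant. So the equivalence preserves the lattices of closed $D^*$-stable subspaces and of closed $\g$-stable subspaces.

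Write $w\cdot\mu=w(\mu+\delta)-\delta$. After tensoring $E_{w\cdot\mu}$ as above, exactly one graded piece has the infinitesimal character of $\mu'$, namely $E_{w\cdot\mu'}$ \cite[II.7]{Jan}. As in Lemma~\ref{lem:cas}, this gives
\[
T_\mu^{\mu'}(E_{w\cdot\mu}[\pi])\cong E_{w\cdot\mu'}[\pi].
\]
Now let $E=E_\lambda$, and write $\lambda+\delta=(a;b_1>\dots>b_d)$. There are two cases.
\begin{itemize}
\item If $a=b_i$ for some $i$, then $E$ has no cohomology, and $E[\pi]$ is a translate of $P_{-i}$.
\item Otherwise let $i$ be the number of the $b_k$ which exceed $a$. Then $E$ has cohomology only in degree $i$, and $E[\pi]$ is a translate of $\Omega^i[\pi]$. By Bott's theorem, the translation functor sends a smooth representation $\rho$ of $D^*$ to $\rho\otimes H^i(X,E)$.
\end{itemize}
Translation and its inverse preserve finite-dimensionality, so all the assertions follow.
\end{proof}

\end{document}
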